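\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\K{{\mathcal K}}
\def\V{{\mathcal V}}
\def\eps{\varepsilon}
\def\div{\mathop{\rm div}\nolimits}
\def\curl{\mathop{\rm curl}\nolimits}
\def\osc{\mathop{\rm osc}}
\def\gp{\nabla^\perp}
\def\one{{\bf 1}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\st}[2]{\medskip\noindent{\bf #1} {\it #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\ep}{\hfill$\Box$\medskip}

\begin{document}
\title{On the condition at infinity for Leray's solutions of the plane steady Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady Navier--Stokes flows in unbounded plane domains obtained by Leray's method of invading domains. We prove that they need not attain the velocity prescribed at infinity. In the whole plane this occurs for every compactly supported force with nonzero resultant, if the viscosity is small. It also occurs in an exterior domain without force. The prescribed velocity is zero, and the invading domains are asymptotic to concentric discs.
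\end{abstract}

\section{Introduction}

Let $\Omega$ be the plane $\R^2$, or the exterior of finitely many disjoint smooth bounded obstacles. In $\Omega$ we consider the problem
\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
-\nu\Delta u+(u\cdot\nabla)u+\nabla p&=&f&\hbox{in }\Omega,\\
\div u&=&0&\hbox{in }\Omega,\\
u&=&a&\hbox{on }\partial\Omega,
\end{array}\right.
\end{equation}
\begin{equation}\label{inf}
u(x)\to u_\infty\quad\hbox{as }|x|\to\infty.
\end{equation}
Here $f\in C_0^\infty(\R^2)$, and the smooth datum $a$ has zero flux through each component of $\partial\Omega$.

In 1933 J. Leray \cite{Leray} proposed to exhaust the plane by bounded domains $G_k$ and to solve
\begin{equation}\label{inv}
\hbox{system (\ref{NS}) in }\Omega\cap G_k,\qquad u_k=u_\infty\ \hbox{ on }\partial G_k .
\end{equation}
For exterior domains he bounded the Dirichlet integrals of the $u_k$ uniformly. A subsequence then converges to a solution of (\ref{NS}) with finite Dirichlet integral (a $D$-solution), which is called a {\it Leray solution}. In three dimensions such a limit satisfies (\ref{inf}). In the plane the Dirichlet integral does not control the value at infinity, and Leray left open whether (\ref{inf}) holds.

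D. Gilbarg and H. Weinberger \cite{GW1}, \cite{GW2} showed that Leray solutions tend in the mean to some constant vector. Ch.J. Amick \cite{Amick88} proved uniform convergence for symmetric flows past an obstacle. M. Korobkov, K. Pileckas and R. Russo \cite{KPR19} proved it for all $D$-solutions. These results do not identify the limit. For the flow past an obstacle at small Reynolds numbers, M. Korobkov and X. Ren \cite{KR} showed that it equals $u_\infty$. J. Guillod, M. Korobkov and X. Ren \cite{GKR} carried out Leray's method in the whole plane. They verified (\ref{inf}) in two cases: when $u_\infty$ is large compared with $f$, and when $u_\infty$ and $\int f\,dx$ both vanish. The general question has remained open (see \cite[Ch.~XII]{Galdi} and, for a recent account, \cite{SZ}).

In this paper we show that Leray solutions may violate (\ref{inf}). We take $u_\infty=0$. Let us call a sequence of bounded simply connected $C^2$ domains {\it almost circular}, if $\overline G_k\subset G_{k+1}$ and
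$$
\{|x|<(1-o(1))\rho_k\}\subset G_k\subset\{|x|<(1+o(1))\rho_k\},\qquad \rho_k\to\infty .
$$
Let $\Omega=\R^2$, let $F=\int f\,dx$, and let $e$ be a unit vector with $F\cdot e>0$. We prove that for small $\nu$ some almost circular sequence produces a Leray solution whose velocity at infinity is close to
\begin{equation}\label{V}
Ve,\qquad V=\frac{F\cdot e}{4\pi\nu}
\end{equation}
(Theorem 1). We also obtain a Leray solution with nonzero limit in the exterior of finitely many discs, with $f=0$ and constant $a$ (Theorem 2). To our knowledge these are the first examples in which the method gives a wrong velocity at infinity. The invading domains are part of the construction. We do not treat exact discs or the case $u_\infty\ne0$.

The starting point is the work on Leray's flux problem \cite{Amick84}, \cite{KPR10}, \cite{KPR15}. There the a priori estimate could fail only through an Euler flow vanishing on the boundary, for instance a circular one. Such flows are ruled out with the help of the maximum principle for the total head pressure; see \cite[Remark 2]{KPR10}. On the scale of $G_k$, however, our data act as a point force, and at this point the maximum principle fails. The solutions $u_k$ form a vortex with nearly constant vorticity, whose radius tends to infinity and whose rim passes by the origin. If the speed on the rim is $V$, the vortex dissipates $4\pi\nu V^2$, whatever its radius. The force supplies the power $VF\cdot e$. The two balance exactly for the value (\ref{V}), and in the limit the vortex is seen from the origin as a uniform stream.

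That vorticity becomes constant along families of closed streamlines is the principle of L. Prandtl and G. Batchelor \cite{Batchelor}. Large eddies fed by a wake are familiar from the formal theory of separation \cite{Cher}. What makes a proof possible here is that we regard $\partial G_k$ as an unknown. The no-slip condition then becomes an obstacle problem for the stream function, and no analysis of the boundary layer is needed.

\section{Notation and preliminary results}

We write $B_\rho(z)$ for a disc, $B_\rho=B_\rho(0)$, $\T=\R/2\pi{\mathbb Z}$, and $\|\cdot\|_p$ for the norm of $L^p$. Further,
$$
\gp=(\partial_2,-\partial_1),\quad \curl g=\partial_1g_2-\partial_2g_1,\quad Nh=-\tfrac1{2\pi}\log|\cdot|*h .
$$
Thus $\curl\gp\psi=-\Delta\psi$. By $H(G)$ we denote the solenoidal fields in $W_0^{1,2}(G)$.

\st{Lemma 1.}{{\rm\cite{KPR19}.} Every $D$-solution of {\rm(\ref{NS})} tends uniformly to a constant vector as $|x|\to\infty$.}

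\st{Lemma 2.}{Let $\psi\in W^{2,p}$, $p>2$, and $\omega\in W^{1,2}\cap C$ in a plane domain.

{\rm(i)} Almost every value of $\psi$ is regular.

{\rm(ii)} If $\gp\psi\cdot\nabla\omega=0$ a.e., then $\omega$ is constant on each component of a regular level set of $\psi$.

{\rm(iii)} If $\omega$ satisfies the maximum and minimum principles in $B_\rho$, then $\osc_{B_s}\omega\le C\|\nabla\omega\|_{L^2(B_\rho)}\log^{-1/2}(\rho/s)$ for $s<\rho$.}

Assertion (i) is proved in \cite{dP}. For (ii) take $\psi$ as a local coordinate. Assertion (iii) is the Courant--Lebesgue lemma.

\st{Lemma 3.}{{\rm(see \cite{KS}, \cite{Caf98}).} Let $D$ be a disc and $h\in L^p(D)$, $2<p<\infty$. The minimizer $\psi$ of $\int_D(\frac12|\nabla\psi|^2-h\psi)$ among nonnegative functions of $W_0^{1,2}(D)$ belongs to $W^{2,p}(D)$ and satisfies
$$
-\Delta\psi=h\one_{\{\psi>0\}},\qquad -\Delta\psi\ge h .
$$
It lies below every nonnegative supersolution and depends continuously on $h$ in $C^1(\overline D)$. If $\psi(z)>0$ and $h\le-c<0$ in $D\cap B_\rho(z)$, then
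\begin{equation}\label{nondeg}
\sup_{D\cap B_\rho(z)}\psi\ge c\rho^2/4 .
\end{equation}}

\st{Lemma 4.}{There is $\eps_1>0$ with the following property. Let $\psi\ge0$ and $\Delta\psi=h\one_{\{\psi>0\}}$ in $B_1$, where $h\in C^{1,\alpha}(B_1)$ and $|h-1|\le\eps_1$ on $\{\psi>0\}$. Suppose that $0\in\partial\{\psi>0\}$ and $|\psi-\frac12(z\cdot n)_+^2|\le\eps_1$ for a unit vector $n$. Then $\partial\{\psi>0\}$ is a $C^2$ curve near $0$, and the points $0$ and $-n/2$ lie in the same component of $\{\psi=0\}$.}

\pf (Compare \cite{Blank}.) Call $\psi$ $\eps$-flat at the scale $s$, if $s^{-2}\psi(s\,\cdot)$ differs in $B_1$ by at most $\eps$ from some $\frac12(z\cdot n_s)_+^2$. Fix a small $\eps_0$. For $h\equiv1$, Caffarelli's regularity theorem \cite{Caf98} gives $\vartheta\in(0,1)$ such that $\eps_0$-flatness at the scale $1$ implies $\eps_0/2$-flatness at the scale $\vartheta$. By compactness and (\ref{nondeg}), for small $\eps_1$ the $\eps_0$-flatness of our $\psi$ passes from each scale $s$ to $\vartheta s$. If also $\eps_1\le\vartheta^2\eps_0$, then $\psi$ is $\eps_0$-flat at all scales $s\le1$.

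Hence $0$ is a regular point. Near it the free boundary is $C^1$ by \cite{Caf77}, and then $C^2$ by \cite{KN}. By (\ref{nondeg}), $\psi$ vanishes on the discs $B_{s/4}(-sn_s/2)$. These overlap for nearby $s$, so their union is connected. \ep

The next lemma is a periodic version of the $L^p$ estimates for the Oseen operator \cite[Ch.~VII]{Galdi}. A bar denotes the mean with respect to $\theta$.

\st{Lemma 5.}{There is $c_0>0$ with the following property. Let $0<\eps\le1$, let $A$ be a measurable matrix with $|A-I|\le c_0$, and let
$$
\partial_\theta w-\eps\div(A\nabla w)=\eps\div H,\qquad (t,\theta)\in\R\times\T,
$$
where $\nabla w$ and $H$ belong to $L^2$ and vanish for $|t|\ge1$. Then
\begin{equation}\label{oseen}
\|w-\bar w\|_q\le C\eps^{1/3}\|H\|_p\quad\hbox{for}\quad (p,q)=\big(\tfrac{15}{14},\tfrac53\big),\ \big(\tfrac{15}{11},\tfrac52\big).
\end{equation}}

\pf First let $A=I$. Averaging gives $\bar w'=-\bar H_1$. The function $w-\bar w$ vanishes for $|t|\ge1$, so we regard it as a function on $\T^2$ with frequencies $k_2\ne0$. Put $\langle s\rangle=(1+s^2)^{1/2}$ and consider the symbols
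$$
\frac{\eps k_jk_l}{ik_2+\eps|k|^2},\qquad
\frac{\eps^{2/3}\langle k_1\rangle^{1/3}\langle k_2\rangle^{1/3}k_j}{ik_2+\eps|k|^2}.
$$
On $|k_2|\ge1/2$ they are bounded uniformly in $\eps$, because $(\eps|k|^2)^{2/3}|k_2|^{1/3}\le\eps|k|^2+|k_2|$. The bounds persist after applying $k_1\partial_{k_1}$ and $k_2\partial_{k_2}$. By the Marcinkiewicz theorem both are multipliers in $L^p$. The first one gives $\|\nabla w\|_p\le C\|H\|_p$. The second one gives (\ref{oseen}), by the Hardy--Littlewood--Sobolev inequality in each variable, since $1/p-1/q=1/3$.

For general $A$ we add $(A-I)\nabla w$ to $H$ and absorb this term in the gradient estimate. \ep

\section{Stream function}

In this section and the next one we work on the scale of the vortex. The variable is $z$, with polar coordinates $(r,\theta)$. Put $z_0=(1,0)$ and $e=(0,1)$. The Rankine vortex is
$$
u_*=2\gp N\one_{B_1}=\min(r,r^{-1})\,e_\theta,\qquad u_*(z_0)=e .
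$$

A number $M$ is given; it will bound the force. We choose, in this order, a small absolute constant $d$, small numbers $\delta$ and $\tau$, a large number $R$ and a small number $\ell$. Each may depend on $M$ and on the previous ones. Constants $C$ depend only on $M$, and in this section they are absolute. Constants $C_R$ may depend on everything except $\ell$. We set
$$
D=B_{2R},\qquad \beta=2/R^2,\qquad \eps=\tau\ell,\qquad \delta'=\delta\log(1/\delta).
$$

Let $\K$ be the set of triples $(\sigma,\xi,\eta)\in\R\times C(\T)\times L^{5/2}(D)$ such that
\begin{equation}\label{K1}
|\sigma-2|\le\sqrt\delta,\qquad \|\xi\|_\infty\le3\delta,\qquad \sum_{m\ne0}|\xi_m|^2\le\delta^2,
\end{equation}
\begin{equation}\label{K2}
\|\eta_0\|_2+\|\nabla N\eta_0\|_\infty\le\delta^2,\qquad \|\eta_0\|_{5/2}\le\ell^{-1/5},
\end{equation}
and $|\eta|\le\beta^2$ in $D\setminus B_2$. Here $\xi_m$ are the Fourier coefficients of $\xi$, and $\eta_0=\eta\one_{B_2}$. The set $\K$ is closed, bounded and convex. To a triple we attach the vorticity
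$$
\widehat\omega=\sigma\one_P-\beta+\eta,\qquad P=\{r<1+\xi(\theta)\},
$$
the function $\psi$ of Lemma 3 with $h=\widehat\omega$, and the set $G=\{\psi>0\}$.

Let $m_0=\sigma|P|+\int\eta_0$ and $R_0=(m_0/\pi\beta)^{1/2}$, so that $|R_0/R-1|\le C\sqrt\delta$. The radial solution of the obstacle problem with $h=\omega_0:=\frac{m_0}\pi\one_{B_1}-\beta$ vanishes for $r\ge R_0$ and equals
$$
\psi_0=\frac{m_0}{2\pi}\Big(\log\frac{R_0}r-\frac12+\frac{r^2}{2R_0^2}\Big)\quad\hbox{for }1\le r\le R_0 .
$$

\st{Lemma 6.}{We have $\psi\ge1/8$ in $B_{R/2}$, $|\psi-\psi_0|\le C/R$ outside $B_{R/2}$, and
\begin{equation}\label{discs}
B_{(1-CR^{-1/2})R_0}\subset G\subset B_{(1+CR^{-1/2})R_0},
\end{equation}
\begin{equation}\label{core}
|\nabla(\psi-\sigma N\one_P)|\le2\delta^2\quad\hbox{in }B_4 .
\end{equation}}

\pf Put $w=N((\widehat\omega-\omega_0)\one_D)$. In $B_2$ the density has zero integral and $L^2$ norm at most $C\sqrt\delta$. Elsewhere it is bounded by $\beta^2$. Hence $|w|\le C\sqrt\delta$ in $D$, and $|w|\le C_1/R$ in $D\setminus B_{R/2}$.

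Since $\psi_0\ge1/4$ in $B_{R/2}$, the function $\psi_0+w+C_1/R$ is a nonnegative supersolution. So it lies above $\psi$. On the other hand, $\psi-\psi_0-w$ is superharmonic in $B_{R_0}$, and it is not less than $-C_1/R$ in $D\setminus B_{R_0}$. Thus $|\psi-\psi_0-w|\le C_1/R$ in $D$.

This proves the first two claims and the left inclusion in (\ref{discs}). The right inclusion follows from (\ref{nondeg}) with $c=\beta/2$. The function $\psi-\psi_0-w$ is harmonic in $B_{R/2}$, so its gradient in $B_4$ is at most $C/R^2$. In $B_4$ the sum $\psi_0+w$ differs by a constant from $\sigma N\one_P+N\eta+\beta r^2/4$. This gives (\ref{core}). \ep

Put $S\xi=\sum_{|m|\ge2}|m|^{-1}\xi_me^{im\theta}$. On the unit circle,
$$
N(\one_P-\one_{B_1})=-\frac1{2\pi}\int_\T\xi(\theta')\log|e^{i\theta}-e^{i\theta'}|\,d\theta'+O(\delta^2)
=\sum_{m\ne0}\frac{\xi_m}{2|m|}e^{im\theta}+O(\delta^2).
$$
The modes $m=\pm1$ correspond to translations of the vortex, and we remove them. Let $\lambda\cdot z$ be the part of degree one in the Fourier series of $\psi$ on the unit circle. Then $|\lambda|\le C\delta$. Fix $\chi_0\in C_0^\infty(B_4)$ equal to $1$ in $B_3$, and define
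$$
\phi=\psi-\chi_0\,\lambda\cdot z,\qquad v=\gp\phi .
$$
The field $v$ is continuous and is supported in $B_{3R/2}$. By (\ref{core}), on the unit circle
\begin{equation}\label{circle}
\phi=\hbox{const}+\tfrac\sigma2S\xi+O(\delta^2).
\end{equation}
The sets $P$ and $B_1$ differ only in a ring of width $6\delta$. Hence (\ref{core}), (\ref{K2}) and interior $L^p$ estimates give
\begin{equation}\label{v}
|v-\tfrac\sigma2u_*|\le C\delta'\ \hbox{ in }B_4,\qquad \|\Delta\phi\|_{L^2(B_2)}\le C,\qquad \|\nabla v\|_{L^{5/2}(B_2)}\le C\ell^{-1/5}.
\end{equation}

In particular, $\partial_r\phi\le-1/4$ for $1/2\le r\le2$. In this ring put $t=\phi(z_0)-\phi$. The set $\{|t|<d\}$ is a thin band around the unit circle, and $(t,\theta)$ are $C^1$ coordinates in it. We redefine $t$ to be $-d$ on the whole inner side of the band and $d$ on the whole outer side. Then $t$ is Lipschitz and $v\cdot\nabla t=0$ everywhere. Write the streamline $\{t=0\}$ through $z_0$ as $r=1+\xi'(\theta)$.

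\st{Lemma 7.}{The function $\xi'$ satisfies the conditions imposed on $\xi$ in {\rm(\ref{K1})}, and its Lipschitz constant is at most $1$.}

\pf By (\ref{circle}) and (\ref{v}), $\xi'=S\xi-S\xi(0)+O(\delta\delta')$ and $|d\xi'/d\theta|\le C\delta'$. It remains to note that
$$
\sum_m|(S\xi)_m|^2\le\frac{\delta^2}4,\qquad \|S\xi\|_\infty\le\Big(2\sum_{m\ge2}m^{-2}\Big)^{1/2}\delta\le1.2\,\delta .
$$
\ep

\section{Vorticity equation}

Let $g\in L^2$ be a vector field which vanishes outside $B_\ell(z_0)$ and satisfies
\begin{equation}\label{g}
\|g\|_{3/2}\le M\ell^{-2/3},\qquad \Big|\int g\cdot e\,dz-4\pi\Big|\le\delta .
\end{equation}
Then $\|g\|_p\le C\ell^{2/p-2}$ for $1\le p\le3/2$. With $v$ as above, we study the linear equation $v\cdot\nabla\omega-\eps\Delta\omega=\eps\curl g$ in $D$. That is, $\omega\in W^{1,2}(D)$ and
\begin{equation}\label{vort}
\int_D\nabla\omega\cdot\nabla\zeta+\frac1\eps\int_D\zeta\,v\cdot\nabla\omega=\int_Dg\cdot\gp\zeta\qquad\forall\,\zeta\in W^{1,2}_0(D).
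\end{equation}
The Dirichlet problem for (\ref{vort}) is uniquely solvable. Away from $\overline B_\ell(z_0)$ the solutions are $C^{1,\alpha}$ and obey the maximum and minimum principles. If $\zeta$ is a function of $t$, the convective term in (\ref{vort}) vanishes.

In the band, let $\bar\omega(t)$ be the mean of $\omega$ with respect to $\theta$. Put
$$
X(\omega)=\|\nabla\omega\|_{L^2(D\cap\{|t|\ge d/4\})},\qquad \nn{h}=\ell^{-1/5}\|h\|_{5/3}+\ell^{1/5}\|h\|_{5/2}.
$$
By H\"older's inequality, after splitting the kernel of $\nabla N$ at the distance $\ell$,
\begin{equation}\label{holder}
\|h\|_2+\|\nabla Nh\|_\infty\le C\nn h .
\end{equation}

\st{Lemma 8.}{Every solution of {\rm(\ref{vort})} satisfies
\begin{equation}\label{ring}
\nn{(\omega-\bar\omega)\one_{\{|t|<d/2\}}}\le C\tau^{1/3}\big(1+\ell^{2/15}X(\omega)\big).
\end{equation}
If $\omega=0$ on $\partial D$, then $X(\omega)\le C$.}

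\pf In the band $dz=J\,dt\,d\theta$ with $J=r/\partial_rt$, and $v\cdot\nabla=J^{-1}\partial_\theta$. So in the variables $(t,\theta)$ the equation reads
$$
\partial_\theta\omega-\eps\div(A\nabla\omega)=\eps\div\widetilde g,\qquad |\widetilde g|\le C|g|,\qquad |A-I|\le C(d+\sqrt\delta).
$$
We fix $d$ so small that $|A-I|\le c_0$. Testing with functions of $t$ that are constant near $t=0$, we see that $(A\nabla\omega)_1$ has zero mean in $\theta$ for a.e. $t$ with $|t|>d/4$.

Let $\chi(t)$ be a cut-off function equal to $1$ for $|t|\le d/2$ and supported in $|t|<d$. Put $w=\chi\omega-\Theta(t)$, where $\Theta'=\chi'\bar\omega$. Then $w$ satisfies the equation of Lemma 5 with
$$
H=\widetilde g-\chi'(\omega-\bar\omega)Ae_1-H_0e_2,\qquad \partial_\theta H_0=\chi'(A\nabla\omega)_1,\quad \bar H_0=0 .
$$
By Poincar\'e's inequality in $\theta$, $\|H\|_p\le C(\ell^{2/p-2}+X(\omega))$. Since $w-\bar w=\chi(\omega-\bar\omega)$ and $\eps=\tau\ell$, estimate (\ref{oseen}) yields (\ref{ring}).

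Now let $\omega=0$ on $\partial D$. Let $\chi_1(t)$ vanish for $|t|\le d/8$ and equal $1$ for $|t|\ge d/4$. Take in (\ref{vort})
$$
\zeta=\chi_1^2\omega-\Theta_1(t),\qquad \Theta_1'=(\chi_1^2)'\bar\omega,\quad \Theta_1(d)=0 .
$$
The convective term vanishes, and $\zeta$ is constant on the support of $g$. Therefore
$$
\int\chi_1^2|\nabla\omega|^2=-\int(\omega-\bar\omega)\nabla\omega\cdot\nabla\chi_1^2 .
$$
Hence $X(\omega)\le C\|\omega-\bar\omega\|_{L^2(\{|t|<d/4\})}\le C\tau^{1/3}(1+X(\omega))$, and for small $\tau$ the claim follows. \ep

For $|c|<d$ define the circulation and the weighted mean vorticity on a streamline:
$$
\Gamma(c)=\int_{\{t=c\}}|v|\,ds,\qquad \mu(c)=\frac1{\Gamma(c)}\int_{\{t=c\}}\omega|v|\,ds .
$$
We now choose the boundary values of $\omega$. The first condition below expresses the balance of forces.

\st{Lemma 9.}{There is exactly one pair $(\kappa,b)\in\R\times\R^2$ for which the solution of {\rm(\ref{vort})} with $\omega=\kappa+b\cdot z$ on $\partial D$ satisfies
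\begin{equation}\label{balance}
\int_D\omega v\,dz=0,\qquad \mu(d/2)=-\beta .
\end{equation}
For this solution $X(\omega)\le C_R$.}

\pf Write $\omega=\kappa+\omega^0+b\cdot z+\zeta_b$. Here $\omega^0\in W_0^{1,2}(D)$ solves (\ref{vort}), and $\zeta_b\in W_0^{1,2}(D)$ solves
\begin{equation}\label{zb}
v\cdot\nabla\zeta_b-\eps\Delta\zeta_b=-b\cdot v .
\end{equation}
Multiplying the equation for $\omega^0$ by $z_j$, we obtain
$$
\int_D\omega^0v_j=-\eps\int_{\partial D}z_j\,\partial_n\omega^0\,ds-\eps\int_Dg\cdot\gp z_j .
$$
The function $\omega^0$ is harmonic for $r>3R/2$, and $X(\omega^0)\le C$. Hence $|\int\omega^0v|\le C_R\eps$.

Multiplying (\ref{zb}) by $\zeta_b$ and using $\int(b\cdot z)(b\cdot v)=0$, we get
\begin{equation}\label{matrix}
b\cdot\int_D(b\cdot z+\zeta_b)v\,dz=-\eps\|\nabla\zeta_b\|_2^2 .
\end{equation}
Next multiply (\ref{zb}) by $\chi(r)\,b\cdot e_\theta$, where $\chi\ge0$ is a fixed nonzero function in $C_0^\infty(1,2)$. By (\ref{v}) this gives $|b|\le C\|\nabla\zeta_b\|_2$.

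So the linear map $b\mapsto\int(b\cdot z+\zeta_b)v$ is invertible. Since $\int v=0$, the first condition in (\ref{balance}) determines $b$, and the second one determines $\kappa$. Finally, (\ref{matrix}) gives $\|\nabla\zeta_b\|_2^2\le C_R|b|$. Thus $|b|+\|\nabla\zeta_b\|_2\le C_R$. \ep

The following lemma is the Prandtl--Batchelor law in the form we need.

\st{Lemma 10.}{Let $\omega$ be the solution from Lemma {\rm9}, and put
$$
\sigma'=\int\frac{g\cdot v}{\Gamma(t)}\,dz,\qquad \eta_0'=\big(\omega+\beta-\sigma'\one_{\{t<0\}}\big)\one_{B_2}.
$$
If $\ell$ is small enough, then for all triples in $\K$ and all $g$ satisfying {\rm(\ref{g})} we have $|\sigma'-2|\le\sqrt\delta$, the function $\eta_0'$ satisfies {\rm(\ref{K2})}, and
\begin{equation}\label{outer}
|\omega+\beta|\le\beta^2\quad\hbox{in }G\cap\{t\ge d/2\}.
\end{equation}}

\pf Below $o(1)$ refers to $\ell\to0$, uniformly in the triple and in $g$.

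1. {\it The band.} On the support of $g$ we have $|t|\le2\ell$. There, by (\ref{v}), $v=\frac\sigma2e+O(\delta')$ and $\Gamma(t)=\pi\sigma+O(\delta')$. So (\ref{g}) gives $|\sigma'-2|\le C\delta'\le\sqrt\delta$.

The value $\mu(t)$ is an average of $\omega$ over the streamline with a bounded density. Hence Lemmas 8 and 9 show that, for small $\ell$,
\begin{equation}\label{eta1}
\nn{\eta_1}\le C\tau^{1/3},\qquad \eta_1:=(\omega-\mu(t))\one_{\{|t|<d/2\}} .
\end{equation}
Let $E=\{c_1<t<c_2\}$, where $|c_1|,|c_2|\le d/2$. Testing (\ref{vort}) with a truncation of $t$ gives $\int_E\nabla\omega\cdot\nabla t=-\int_Eg\cdot v$. By the divergence theorem,
$$
\Gamma\Big|_{c_1}^{c_2}=\int_E\Delta t,\qquad \mu\Gamma\Big|_{c_1}^{c_2}=\int_E(\omega\Delta t-g\cdot v).
$$
So $\Gamma$ and $\mu$ are absolutely continuous, and the coarea formula yields
$$
\mu(c_2)-\mu(c_1)=\int_E\frac{\eta_1\Delta t-g\cdot v}{\Gamma(t)}\,dz .
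$$
By (\ref{v}), (\ref{holder}) and (\ref{eta1}), the term with $\eta_1$ is at most $C\tau^{1/3}$. Therefore
\begin{equation}\label{mu}
\big|\mu(c)+\beta-\sigma'\one_{\{c<0\}}\big|\le
\begin{cases}C\tau^{1/3},&2\ell<|c|\le d/2,\\ C,&|c|\le2\ell.\end{cases}
\end{equation}

2. {\it The edges of the band.} Since $X(\omega)\le C_R$, Lemma 2 (iii) gives a modulus of continuity for $\omega$ near the curves $t=\pm d/2$ which does not depend on $\ell$. Also $\|\eta_1\|_{5/3}\le C\ell^{1/5}$. It follows that
\begin{equation}\label{edge}
\omega=\mu(\pm d/2)+o(1)\quad\hbox{on }\{t=\pm d/2\}.
\end{equation}
By the maximum principle, $\omega=\mu(-d/2)+o(1)$ in the whole region $\{t\le-d/2\}$.

3. {\it The outer region.} Let $\gamma\subset D$ be a Jordan curve surrounding $\overline B_2$. We claim that the ranges of $\omega$ on $\gamma$ and on $\{t=d/2\}$ intersect. Otherwise some interval $[s_1,s_2]$ lies strictly between them. In the region between the curves put $\zeta=\min(\max(\omega,s_1),s_2)$. Extend $\zeta$ by constants to both sides, and subtract the outer constant. Where $\nabla\zeta\ne0$, the difference $\omega-\zeta$ is a fixed constant. Hence the convective term in (\ref{vort}) vanishes, and we get $\nabla\zeta=0$. This is impossible.

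Consider any sequence of data with $\ell_k\to0$. After passing to a subsequence, $\psi_k\to\psi$ uniformly in $D$ and weakly in $W^{2,3}(D\setminus B_3)$. By (\ref{edge}), the bound for $X(\omega_k)$ and Lemma 2 (iii), we may also assume that $\omega_k\to\omega$ locally uniformly and weakly in $W^{1,2}$ in $D\setminus\overline B_2$. Since $\eps_k\to0$, we have $\gp\psi\cdot\nabla\omega=0$ for $r>4$.

Let $c\in(0,1/8)$ be a regular value of $\psi$ in $D\setminus B_3$. The set $\{\psi>c\}$ contains $B_{R/2}$. It is connected, because $\psi$ is subharmonic outside $\overline B_2$. So it lies inside a Jordan curve $\gamma\subset\{\psi=c\}$. By Lemma 2 (ii), $\omega$ is constant on $\gamma$. By the claim and (\ref{edge}), this constant is $-\beta$. The maximum principle now shows that $\omega_k\to-\beta$ uniformly between $\{t=d/2\}$ and $\gamma$.

By Lemma 2 (i) we can let $c\to0$. Thus $\omega=-\beta$ on $\overline{\{\psi>0\}}\setminus B_3$. By (\ref{nondeg}), the sets $\{\psi_k>0\}$ lie in shrinking neighbourhoods of $\overline{\{\psi>0\}}$. Hence $\omega_k+\beta\to0$ uniformly on $\{\psi_k>0\}\cap\{t\ge d/2\}$. As the sequence was arbitrary, $\omega=-\beta+o(1)$ in $G\cap\{t\ge d/2\}$. This proves (\ref{outer}).

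4. By (\ref{mu}) and steps 2 and 3, $\|\eta_0'-\eta_1\|_{5/2}\le C\tau^{1/3}+o(1)$. Together with (\ref{eta1}) and (\ref{holder}) this gives
$$
\|\eta_0'\|_2+\|\nabla N\eta_0'\|_\infty+\ell^{1/5}\|\eta_0'\|_{5/2}\le C\tau^{1/3}+o(1).
$$
We fix $\tau$ so that $C\tau^{1/3}\le\delta^2/2$, and (\ref{K2}) follows. This choice does not depend on $R$. \ep

\section{Existence theorems}

We return to the physical variable $x=(z-z_0)/\ell$. By (\ref{v}), the restriction of $v(z_0+\ell x)$ to $B_1$ lies in
$$
\V=\{{\sf v}\in W^{1,5/2}(B_1):\ \div{\sf v}=0,\ \|{\sf v}\|_{W^{1,5/2}}\le C_0\},
$$
where $C_0$ is an absolute constant. To include obstacles, we let the force depend on the velocity. A bounded continuous map ${\sf g}:\V\to L^2(B_1)$ is called {\it $(M,\delta)$-admissible}, if
$$
\|{\sf g}[{\sf v}]\|_{3/2}\le M,\qquad \Big|\int{\sf g}[{\sf v}]\cdot e\,dx-4\pi\Big|\le\delta\qquad\forall\,{\sf v}\in\V .
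$$
We extend ${\sf g}[{\sf v}]$ by zero outside $B_1$.

\st{Lemma 11.}{Let $M$ be given, let $\delta\le\delta_0(M)$ and $\tau\le\tau_0(M,\delta)$, and let $\sf g$ be $(M,\delta)$-admissible. Then there are an almost circular sequence $G_k$ and weak solutions ${\sf v}_k\in H(G_k)$ of
\begin{equation}\label{scaled}
-\tau\Delta{\sf v}_k+({\sf v}_k\cdot\nabla){\sf v}_k+\nabla p_k=\tau\,{\sf g}[{\sf v}_k]
\end{equation}
such that ${\sf v}_k|_{B_1}\in\V$, $\|\nabla{\sf v}_k\|_2\le C$, and
\begin{equation}\label{close}
\limsup_{k\to\infty}\ \sup_{B_\rho}|{\sf v}_k-e|\le C\sqrt\delta\qquad\hbox{for every }\rho>0 .
\end{equation}}

\pf 1. Fix a large $R$ and then a small $\ell$. For $(\sigma,\xi,\eta)\in\K$ construct $\psi$, $v$ and $\xi'$ as in Section 3. Put
$$
g(z)=\ell^{-2}\,{\sf g}[v(z_0+\ell\,\cdot)]\Big(\frac{z-z_0}\ell\Big).
$$
This field satisfies (\ref{g}). Let $\omega$, $\sigma'$ and $\eta_0'$ be given by Lemmas 9 and 10. Define $\eta'$ to be $\eta_0'$ in $B_2$, and to be $\omega+\beta$ truncated at the levels $\pm\beta^2$ in $D\setminus B_2$. By Lemmas 7 and 10, the map $(\sigma,\xi,\eta)\mapsto(\sigma',\xi',\eta')$ sends $\K$ into itself.

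This map is continuous. Indeed, $\widehat\omega\in L^{5/2}(D)$ depends continuously on the triple. Hence so do, in turn, $v\in C(\overline D)\cap W^{1,5/2}(B_2)$, $\xi'\in C(\T)$, $g\in L^2$, $(\kappa,b)$, $\omega\in W^{1,2}(D)$ and $\sigma'$. The image is precompact, because the $\xi'$ are uniformly Lipschitz and, for fixed $\ell$, the $\omega$ are bounded in $W^{1,2}(D)$. By Schauder's theorem there is a fixed point.

2. At the fixed point $P=\{t<0\}$, so $\widehat\omega=\omega$ in $B_2$. By (\ref{outer}) the truncation is inactive in $G$, so $\widehat\omega=\omega$ in all of $G$. Thus the field $u=\gp\psi$ is continuous, vanishes outside $G$, and $\curl u=\omega\one_G$.

Every compactly supported solenoidal field in $W^{1,2}$ satisfies $\int u\curl u=0$. Hence $\int\omega u=0$. Subtracting the first equality in (\ref{balance}), we find
$$
0=\int\omega\,\gp(\chi_0\,\lambda\cdot z)=\int(\sigma\one_P+\eta)\,\gp(\chi_0\,\lambda\cdot z).
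$$
Therefore $\sigma|P|\,|\lambda|\le C(\delta^2+\beta^2)|\lambda|$. This forces $\lambda=0$, that is, $v=u$.

Now (\ref{vort}) says that the field $\eps\gp\omega+\omega\nabla\psi-\eps g$ has zero curl in the disc $D$. So it is a gradient. In $G$ we have
$$
\gp\omega=-\Delta u,\qquad \omega\nabla\psi=(u\cdot\nabla)u-\tfrac12\nabla|u|^2 .
$$
Consequently
\begin{equation}\label{macro}
-\eps\Delta u+(u\cdot\nabla)u+\nabla p=\eps g\ \hbox{ in }G,\qquad u=0\ \hbox{ on }\partial G .
\end{equation}
Moreover $\int|\nabla u|^2=\int_G\widehat\omega^2\le C$, and $|u-u_*|\le C\sqrt\delta$ in $B_4$.

3. The set $G$ is connected, since it contains $B_{R/2}$ and $\psi$ is subharmonic outside $\overline B_2$. Let $z_1\in\partial G$ and $n=-z_1/|z_1|$. By Lemma 6 and the formula for $\psi_0$, for small $s$,
$$
\Big|\frac{\psi(z_1+sR_0z)}{\beta s^2R_0^2}-\frac12(z\cdot n)_+^2\Big|\le C\big(s+s^{-2}R^{-1/2}\big),\qquad |z|<1 .
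$$
Near $z_1$ the function $-\omega/\beta$ is $C^{1,\alpha}$, and in $G$ it differs from $1$ by at most $\beta$. For a small absolute $s$ and large $R$, Lemma 4 applies. It shows that $\partial G$ is of class $C^2$. It also shows that $z_1$ is connected, within the complement of $G$, to the exterior of the larger disc in (\ref{discs}). So $G$ is simply connected.

4. Take $R=R_k\to\infty$, and then $\ell=\ell_k\to0$ so fast that the domains $G_k=(G-z_0)/\ell_k$ increase. By (\ref{discs}) they are almost circular. Put ${\sf v}_k(x)=u(z_0+\ell_kx)$. Then (\ref{macro}) becomes (\ref{scaled}), and the Dirichlet integral is unchanged. Estimate (\ref{close}) holds because $u_*(z_0)=e$. \ep

\st{Theorem 1.}{Let $\Omega=\R^2$, $f\in C_0^\infty(\R^2)$ and $F=\int f\,dx$. Let $e$ be a unit vector with $F\cdot e>0$, and let $0<\epsilon<1$. Then for every sufficiently small $\nu>0$ there are an almost circular sequence $G_k$ and solutions $u_k$ of {\rm(\ref{inv})} with $u_\infty=0$, whose Dirichlet integrals are bounded and which converge to a $D$-solution $u$ of {\rm(\ref{NS})} satisfying
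$$
\sup_{\R^2}|u-Ve|\le\epsilon V,\qquad V=\frac{F\cdot e}{4\pi\nu}.
$$
In particular, this Leray solution tends to a nonzero vector at infinity.}

\pf After a rotation and a scaling we may assume that $e=(0,1)$ and that $f$ is supported in $B_1$. The constant map ${\sf g}=4\pi f/(F\cdot e)$ is $(M,\delta)$-admissible for every $\delta$, with $M$ independent of $\nu$. Choose $\delta\le\delta_0(M)$ so that $C\sqrt\delta\le\epsilon$ in (\ref{close}). For small $\nu$, the number $\tau=\nu/V=4\pi\nu^2/(F\cdot e)$ does not exceed $\tau_0(M,\delta)$.

Apply Lemma 11 and put $u_k=V{\sf v}_k$. Since $\tau V=\nu$ and $\tau V^2{\sf g}=f$, these fields solve (\ref{inv}). A subsequence converges weakly in $W^{1,2}_{loc}$ and, by interior regularity, locally with all derivatives. The limit is a $D$-solution. The estimate follows from (\ref{close}), and the last assertion follows from Lemma 1. \ep

\noindent{\bf Remark 1.} As $e$ varies, the vectors $w=Ve$ trace the circle $F\cdot w=4\pi\nu|w|^2$. Thus, for a fixed force with $F\ne0$, the number of different velocities at infinity produced by Leray's method tends to infinity as $\nu\to0$.

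\medskip
We now replace the force by small obstacles. The correctors are of the kind used for perforated domains \cite{Allaire}.

\st{Theorem 2.}{For every $\nu>0$ there are a domain $\Omega$, which is the exterior of finitely many disjoint discs, and a constant vector $a$ with the following property. Problem {\rm(\ref{inv})} with $f=0$ and $u_\infty=0$ has solutions $u_k$, for some almost circular sequence $G_k$, whose Dirichlet integrals are bounded and which converge to a $D$-solution with nonzero limit at infinity.}

\pf 1. Divide the square $[-\frac12,\frac12]^2$ into $n^2$ equal squares with centres $x^j$, and put $s=1/2n$. The obstacles are the discs $K_j=\overline B_\rho(x^j)$, where $\rho\ll s$. Let $\chi_j$ be rescaled copies of a radial cut-off function, equal to $1$ in $B_{s/2}(x^j)$ and supported in $B_{3s/4}(x^j)$. With $r_j=\max(|x-x^j|,\rho)$, define
$$
\Sigma_j=-\frac{x_1-x_1^j}{n^2}\Big(\log\frac s{r_j}-\frac{\rho^2}{2r_j^2}\Big),\qquad Z=\sum_j\gp(\chi_j\Sigma_j).
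$$
The field $\gp\Sigma_j$ is the Stokes flow around a translating disc. In $K_j$ it equals $\alpha e$, where $\alpha=n^{-2}(\log(s/\rho)-\frac12)$. The disc exerts the force $4\pi e/n^2$ on the fluid. Cutting off the pressures as well, we obtain outside the obstacles
$$
-\Delta Z+\nabla q=-{\sf g}_0,\qquad |{\sf g}_0|\le C_2,\qquad \int{\sf g}_0\,dx=4\pi e .
$$
Here ${\sf g}_0$ is supported where $\nabla\chi_j\ne0$ for some $j$, and $C_2$ is absolute. Since $|\nabla Z|\le Cn^{-2}/r_j$ in $B_s(x^j)$, we also have $\|\nabla Z\|_{9/5}\le C/n$.

2. For ${\sf v}\in\V$ let $w_j=\gp\Psi_j$, $\Psi_j\in W_0^{2,2}(B_s(x^j))$, minimize the Dirichlet integral among such fields that equal $\sf v$ in $K_j$. It solves the Stokes system in $B_s(x^j)\setminus K_j$.

To estimate the minimum, split ${\sf v}$ into ${\sf v}(x^j)$ and a remainder. The constant is extended by a rotated multiple of $\gp(\chi_j\Sigma_j)$. For the remainder we cut off its stream function at the distance $2\rho$. Since $W^{1,5/2}\subset C^{1/5}$, this gives
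$$
\|\nabla w_j\|_2^2\le C\big(\log^{-1}(s/\rho)+\rho^{2/5}\big).
$$
Put $w=\sum_j\gp(\chi_j\Psi_j)$. Outside the obstacles $-\Delta w+\nabla q'={\sf k}$, where $\sf k$ is supported in the same rings as ${\sf g}_0$. By interior estimates, $\|{\sf k}\|_\infty+\|\nabla w\|_2\to0$ as $\rho\to0$ with $n$ fixed, uniformly on $\V$.

3. Let $W=Z-w$ and
$$
{\sf g}[{\sf v}]={\sf g}_0+{\sf k}-\tau^{-1}\big(({\sf v}\cdot\nabla)W+(W\cdot\nabla){\sf v}+(W\cdot\nabla)W\big).
$$
By the $L^p$ theory of the Stokes system \cite[Ch.~IV]{Galdi}, ${\sf v}\mapsto W$ is a bounded affine map in $W^{1,5/2}(B_1)$. So ${\sf g}:\V\to L^2(B_1)$ is bounded and continuous. By the Sobolev and H\"older inequalities,
$$
\|{\sf g}[{\sf v}]-{\sf g}_0\|_{3/2}\le C\|{\sf k}\|_\infty+C\tau^{-1}\big(\|\nabla W\|_{9/5}+\|\nabla W\|_{9/5}^2\big).
$$
Put $M=3C_2+1$. Choose $\delta\le\delta_0(M)$ with $C\sqrt\delta\le1/2$ in (\ref{close}), and put $\tau=\tau_0(M,\delta)$. Then take $n$ large and $\rho$ small. The map $\sf g$ is now $(M,\delta)$-admissible.

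Let ${\sf v}_k$ be given by Lemma 11, and let $W_k$ be the corresponding fields $W$. By the definition of $\sf g$, the sum ${\sf v}_k+W_k$ solves the Navier--Stokes equations with viscosity $\tau$ and without force in $G_k\setminus\bigcup K_j$. It equals $\alpha e$ on the obstacles and vanishes on $\partial G_k$. Hence $u_k=(\nu/\tau)({\sf v}_k+W_k)$ solves (\ref{inv}) with $a=(\nu/\tau)\alpha e$.

The Dirichlet integrals of the $u_k$ are bounded, so a subsequence converges to a $D$-solution $u$. Since $W_k=0$ outside $B_1$, estimate (\ref{close}) gives $|u|\ge\nu/2\tau$ there. Lemma 1 completes the proof. \ep

\noindent{\bf Remark 2.} Theorems 1 and 2 show that (\ref{inf}) cannot be deduced from (\ref{inv}) and the bound for the Dirichlet integrals, even if the invading domains are almost circular. They do not assert that problem (\ref{NS}), (\ref{inf}) has no solution, since other approximating sequences may behave differently. Whether the failure can occur for exact discs, or for the flow past an obstacle at rest ($a=0$, $f=0$, $u_\infty\ne0$), is not decided here.

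\begin{thebibliography}{99}\small
\bibitem{Allaire} G. Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes I, {\it Arch. Rational Mech. Anal.} 113 (1991), 209--259.
\bibitem{Amick84} Ch.J. Amick, Existence of solutions to the nonhomogeneous steady Navier--Stokes equations, {\it Indiana Univ. Math. J.} 33 (1984), 817--830.
\bibitem{Amick88} Ch.J. Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane, {\it Acta Math.} 161 (1988), 71--130.
\bibitem{Batchelor} G.K. Batchelor, On steady laminar flow with closed streamlines at large Reynolds number, {\it J. Fluid Mech.} 1 (1956), 177--190.
\bibitem{Blank} I. Blank, Sharp results for the regularity and stability of the free boundary in the obstacle problem, {\it Indiana Univ. Math. J.} 50 (2001), 1077--1112.
\bibitem{Caf77} L.A. Caffarelli, The regularity of free boundaries in higher dimensions, {\it Acta Math.} 139 (1977), 155--184.
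\bibitem{Caf98} L.A. Caffarelli, The obstacle problem revisited, {\it J. Fourier Anal. Appl.} 4 (1998), 383--402.
\bibitem{Cher} S.I. Chernyshenko, Asymptotic theory of global separation, {\it Appl. Mech. Rev.} 51 (1998), 523--536.
\bibitem{dP} L. de Pascale, The Morse--Sard theorem in Sobolev spaces, {\it Indiana Univ. Math. J.} 50 (2001), 1371--1386.
\bibitem{Galdi} G.P. Galdi, {\it An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{GW1} D. Gilbarg, H.F. Weinberger, Asymptotic properties of Leray's solution of the stationary two-dimensional Navier--Stokes equations, {\it Russian Math. Surveys} 29 (1974), 109--123.
\bibitem{GW2} D. Gilbarg, H.F. Weinberger, Asymptotic properties of steady plane solutions of the Navier--Stokes equations with bounded Dirichlet integral, {\it Ann. Scuola Norm. Sup. Pisa} 5 (1978), 381--404.
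\bibitem{GKR} J. Guillod, M. Korobkov, X. Ren, Existence and uniqueness for plane stationary Navier--Stokes equations with compactly supported force, {\it Comm. Math. Phys.} 397 (2023), 729--762.
\bibitem{KN} D. Kinderlehrer, L. Nirenberg, Regularity in free boundary problems, {\it Ann. Scuola Norm. Sup. Pisa} 4 (1977), 373--391.
\bibitem{KS} D. Kinderlehrer, G. Stampacchia, {\it An Introduction to Variational Inequalities and Their Applications}, Academic Press, 1980.
\bibitem{KPR10} M.V. Korobkov, K. Pileckas, R. Russo, On the flux problem in the theory of steady Navier--Stokes equations with nonhomogeneous boundary conditions, arXiv:1009.4024.
\bibitem{KPR15} M.V. Korobkov, K. Pileckas, R. Russo, Solution of Leray's problem for stationary Navier--Stokes equations in plane and axially symmetric spatial domains, {\it Ann. of Math.} 181 (2015), 769--807.
\bibitem{KPR19} M.V. Korobkov, K. Pileckas, R. Russo, On convergence of arbitrary $D$-solution of steady Navier--Stokes system in 2D exterior domains, {\it Arch. Rational Mech. Anal.} 233 (2019), 385--407.
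\bibitem{KR} M. Korobkov, X. Ren, Leray's plane stationary solutions at small Reynolds numbers, {\it J. Math. Pures Appl.} 158 (2022), 71--89.
\bibitem{Leray} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, {\it J. Math. Pures Appl.} 12 (1933), 1--82.
\bibitem{SZ} Y. Sun, G. Zhang, A Liouville theorem for steady Navier--Stokes flows in the upper half-plane, arXiv:2611.41359.
\end{thebibliography}
\end{document}
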